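\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=30mm,a4paper]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Claim}{Claim}
\newtheorem{Conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Exc}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\di}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{The exceptional set in the uniform Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Bandi, Fregoli and Kleinbock proposed a uniform version of Littlewood's conjecture for $m\times n$ matrices. For pairs of real numbers it is false, and the counterexamples have full Hausdorff dimension. We show that for three or more numbers the counterexamples have dimension at most $1/2$, and that for all matrices with $\max(m,n)\geq3$ they have dimension at most $1$. Any improvement of the bound $1/2$ for three numbers would prove the discrete Littlewood conjecture. We also disprove the uniform conjecture for $2\times2$ matrices. The upper bounds combine the entropy methods of Einsiedler, Katok and Lindenstrauss with a connectedness argument in the plane.
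\end{abstract}

\section{Introduction}

Write $\di{x}$ for the distance from $x\in\R$ to $\Z$, and $|\cdot|$ for the largest absolute value of an entry of a vector or matrix. For $q\in\Z^n$ put $\Pi_+(q)=\prod_j\max(1,|q_j|)$. Given a real $m\times n$ matrix $\Theta$ with rows $\Theta_1,\dots,\Theta_m$, and $Q\geq1$, let
$$\chi(\Theta,Q):=Q\cdot\min\Big\{\prod_{i=1}^m\di{\Theta_iq}\ \Big|\ q\in\Z^n\setminus\{0\},\ \Pi_+(q)\leq Q\Big\}.$$
Dirichlet's theorem gives $\chi\leq1$. Bandi, Fregoli and Kleinbock \cite{BFK} proved that when $\max(m,n)>1$ one has $\chi(\Theta,Q)\to0$ for almost every $\Theta$. They asked whether this holds for every $\Theta$ \cite[Question 1.11]{BFK}, a statement now called \textbf{the uniform Littlewood conjecture}. Its \textbf{exceptional set} is
$$\Exc_{m,n}:=\{\Theta\mid\limsup_{Q\to\infty}\chi(\Theta,Q)>0\}.$$
For $(m,n)=(2,1)$, replacing $\limsup$ by $\liminf$ gives the exceptional set in the classical conjecture of Littlewood, which has Hausdorff dimension zero by the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL}. The set $\Exc_{2,1}$, however, is now known to have full dimension. We decide whether this abundance of counterexamples persists for more than two numbers.

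A pair $(x,y)$ is \textbf{very well multiplicatively approximable} if, for some $\delta>0$, there are infinitely many $N\in\mathbb N$ with $\di{Nx}\di{Ny}<N^{-1-\delta}$.

\begin{Theorem}\label{T1}
For every $m\geq3$,
$$\dim_H\Exc_{m,1}=\dim_H\Exc_{1,m}\leq\tfrac12.$$
Moreover, for all $x\in\Exc_{m,1}$ outside a set of Hausdorff dimension zero, every pair of coordinates of $x$ is very well multiplicatively approximable.
\end{Theorem}

Let us compare this with earlier work. In \cite{Sch}, Schleischitz showed that $\Exc_{2,1}$ is residual, and listed the case of three numbers as an open problem. In \cite{Mo}, Moshchevitin gave a simpler disproof for pairs. In \cite{Shu}, Shulga proved $\dim_H\Exc_{2,1}\geq3/2$. In \cite{NWY}, Neckrasov, Wu and Yang proved that $\Exc_{2,1}$ is hyperplane absolute winning, and hence has dimension $2$. In \cite{Mi}, Mirzadeh obtained a dimension drop for the superlevel sets of $\limsup\chi$. To our knowledge, no upper bound smaller than $mn$ was known for the dimension of any $\Exc_{m,n}$.

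We do not decide whether $\Exc_{3,1}$ is empty. Its emptiness would imply Littlewood's conjecture for triples, as well as Conjecture \ref{C1} below.

\subsection{Matrices, and the role of the number $1/2$}

\begin{Theorem}\label{T2}
\begin{enumerate}[(a)]
\item If $\max(m,n)\geq3$, then $\dim_H\Exc_{m,n}\leq1$.
\item The set $\Exc_{2,2}$ is residual. In particular, the uniform Littlewood conjecture is false for $2\times2$ matrices.
\end{enumerate}
\end{Theorem}

The exact dimension in Theorem \ref{T1} is tied to two open conjectures. The first is the discrete Littlewood conjecture (see \cite{Il}), which we state for arbitrary moduli. The second goes back to Cassels and Swinnerton-Dyer \cite{CSD}, and is due in this form to Margulis.

\begin{Conjecture}\label{C1}
$\displaystyle\max_{a,a'\in\Z}\ \min_{0<q<N}q\,\di{qa/N}\di{qa'/N}\to0$ as $N\to\infty$.
\end{Conjecture}

\begin{Conjecture}\label{C2}
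Every bounded orbit of the diagonal group in $SL_3(\R)/SL_3(\Z)$ is compact.
\end{Conjecture}

\begin{Theorem}\label{T3}
\begin{enumerate}[(a)]
\item If Conjecture \ref{C1} is false, then $\Exc_{3,1}$ is residual and $\dim_H\Exc_{3,1}=1/2$.
\item If Conjecture \ref{C2} is true, then $\dim_H\Exc_{m,n}=0$ whenever $\max(m,n)\geq3$.
\end{enumerate}
\end{Theorem}

In section 2 we attach to a counterexample a large triangular piece of an orbit of a rank two diagonal subgroup of $SL_4(\R)$, and we locate the invariant measures of positive entropy (Theorem \ref{T4}). This subgroup is not maximal, and in contrast with \cite{EKL} it does have compactly supported measures of positive entropy. In section 3 we show that these measures only affect certain triangular obstacles in the orbit, and that a path can go around an obstacle at negligible cost. The outcome is a covering theorem (Theorem \ref{T5}), which is the core of the paper. Theorems \ref{T1}--\ref{T3} are proved in section 4. The proofs of all lemmas are collected in section 5.

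The idea of bounding dimension by entropy and averaging over a higher rank group comes from \cite{EKL}. Theorem \ref{T4} is an application of the high and low entropy theorems \cite{EK,EL1}, and its last step adapts the treatment of exceptional returns in \cite{EKL}. The use of fractions with bounded partial quotients in Theorem \ref{T2}(b) follows \cite{Sch}.

\section{A diagonal action of rank two}

Let $E_{m,n}(c,Q)$ be the set of $\Theta\in(\R/\Z)^{mn}$ with $\chi(\Theta,Q)\geq c$. Since $\chi(\Theta,Q)/Q$ is non-increasing in $Q$, modulo $1$ we have
\begin{equation}\label{limsup}
\Exc_{m,n}=\bigcup_{c\in\mathbb Q_{>0}}\ \limsup_{T\in\mathbb N}E_{m,n}(c,e^T).
\end{equation}
In sections 2 and 3, $c>0$ is fixed, $T$ is a large integer, $Q=e^T$ and $E=E_{3,1}(c,Q)$.

Identify $\R^3$ with $\{v\in\R^4\mid v_4=0\}$. For $w\in\R^3$ let $a_w=\operatorname{diag}(e^{w_1},e^{w_2},e^{w_3},1)$, acting on $\R^4$ and on $\R^3$. Put
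$$\mathfrak a=\{t\in\R^3\mid t_1+t_2+t_3=0\},\quad A=\{a_t\mid t\in\mathfrak a\},\quad\beta=(1,-1,0),\quad b=a_\beta,$$
with the convention $t_4=0$. For $x\in\R^3$ consider the following lattice and its dual:
$$\Lambda_x=\{(qx-p,\,q/Q)\mid(p,q)\in\Z^3\times\Z\},\qquad\Lambda_x^*=\{(k,\,Q(l-k\cdot x))\mid(k,l)\in\Z^3\times\Z\}.$$
For $s\geq0$ define the triangle
$$\Delta_s:=\{w\in\R^3\mid w_1+w_2+w_3=T,\ w_1,w_2,w_3\geq s\},$$
whose \textbf{faces} are $F_i=\Delta_s\cap\{w_i=s\}$.

Let $x\in E$ and $w\in\Delta_0$. A nonzero vector of the unimodular lattice $a_w\Lambda_x$ has norm at least $1$ if $q=0$ or $|q|>Q$. Otherwise the product of its first three coordinates is at least $c$ in absolute value. By Mahler's criterion there is therefore $\rho=\rho(c)\in(0,1)$ such that
$$a_w\Lambda_x\in K\qquad(x\in E,\ w\in\Delta_0),$$
where $K$ is the compact set of unimodular lattices $\Lambda$ for which neither $\Lambda$ nor $\Lambda^*$ has a nonzero vector of norm less than $\rho$. We use two elementary facts about $\Lambda\in K$.
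\begin{enumerate}[(G1)]
\item Independent vectors $v,z\in\Lambda$ satisfy $|v\wedge z|\gg\rho^2$, by Minkowski's theorem in the plane they span.
\item If $v\in\Lambda$ is primitive, with $|v|$ and $1/|v_4|$ bounded, then the projection of $\Lambda$ to $\R^3$ along $v$ lies in a fixed compact set of lattices. Indeed, its covolume is $1/|v_4|$, and by (G1) it has no short vectors.
\end{enumerate}
Define the compact $A$-invariant sets
$$Y=\{\Lambda\mid A\Lambda\subset K\},\qquad B=\{\Lambda\in Y\mid\Lambda\text{ or }\Lambda^*\text{ contains }\lambda e_4\text{ for some }0<\lambda\leq1/\rho\}.$$
Both are preserved by duality and by permutations of the first three coordinates.

For $i\neq j$ let $U_{ij}$ be the group of matrices $u_{ij}(r)=I+re_ie_j^{\top}$. Let $G_t^-$ be the group generated by the $U_{ij}$ with $t_i<t_j$. A measure is \textbf{$U$-transient} if there is a conull set $X'$ such that $u\in U$ and $\Lambda,u\Lambda\in X'$ imply $u=I$. Equivalently, its leafwise measures along $U$ are trivial. No two of the twelve functionals $t_i-t_j$ on $\mathfrak a$ are positive multiples of each other, so the $U_{ij}$ are the coarse Lyapunov subgroups of $A$.

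We now state the results we need. In (F1)--(F3), $\mu$ is an $A$-invariant ergodic probability measure on $SL_4(\R)/SL_4(\Z)$, and $\mu^U_\Lambda$ are its normalized leafwise measures.
\begin{enumerate}[(F1)]
\item \emph{Entropy formula and product structure} (\cite{EK}, \cite[\S\S6--9]{EL2}). There are $\kappa_{ij}\in[0,1]$ with $h_\mu(a_t)=\sum\kappa_{ij}\max(t_i-t_j,0)$, and $\kappa_{ij}=0$ exactly when $\mu$ is $U_{ij}$-transient. The leafwise measure along $G_t^-$ is the product of those along the $U_{ij}\subset G_t^-$. For a non-ergodic $A$-invariant measure, the leafwise measures agree almost everywhere with those of the ergodic components.
\item \emph{High entropy} (\cite{EK}, \cite[\S9]{EL2}). If $i,j,k$ are distinct and $\kappa_{ij},\kappa_{jk}>0$, then $\mu$ is $U_{ik}$-invariant.
\item \emph{Low entropy} (\cite[Theorem 1.4]{EL1}, also recalled in \cite{EL3}). Let $U=U_{ij}\subset G_t^-$ with $\kappa_{ij}>0$. Then at least one of the following holds.
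\begin{enumerate}[(a)]
\item Every conull set contains distinct points $\Lambda,\Lambda'$ of one $G_t^-$-orbit with $\mu^U_\Lambda=\mu^U_{\Lambda'}$.
\item For every neighborhood $V$ of $I$ in the centralizer of $U$, there are $\delta>0$ and a set $X'$ of positive measure such that $\Lambda'\in V\Lambda$ whenever $\Lambda,\Lambda'\in X'$ are $\delta$-close and $\mu^U_\Lambda=\mu^U_{\Lambda'}$.
\end{enumerate}
\item (\cite[Corollary 1.4 and \S9]{EKL}.) A compactly supported probability measure on $SL_3(\R)/SL_3(\Z)$ which is invariant under the positive diagonal group has zero entropy for each element of that group. In any dimension, the entropy of a diagonal element is upper semicontinuous on the invariant probability measures of a compact invariant set.
\end{enumerate}

\begin{Theorem}\label{T4}
Let $\mu$ be an $A$-invariant ergodic probability measure on $Y$. Then $\kappa_{ij}=0$ for $i,j\leq3$, and $h_\mu(b)\leq1$. If $h_\mu(b)>0$, then $\mu(B)=1$.
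\end{Theorem}

\begin{proof}[Proof of Theorem \ref{T4}]
\textbf{Case 1: $\mu$ is invariant under some $U_{ij}$.} By symmetry and duality we may assume that this group is $U_{12}$ or $U_{14}$. Let $\Lambda\in\operatorname{supp}\mu$.

Suppose that it is $U_{12}$. Minkowski's theorem gives a nonzero $v\in\Lambda$ with $|v_2|,|v_3|,|v_4|<\rho$. If $v_2\neq0$, an element of $U_{12}$ makes $v_1$ vanish. If $v_2=0$, a power of $b$ makes $v_1$ small. Both contradict $\operatorname{supp}\mu\subset K$.

So the group is $U_{14}$. If some $v\in\Lambda$ had $0<|v_4|<\rho$, we could make $v_1$ vanish using $U_{14}$ and then contract $v_2,v_3$ using $A$, which is again impossible. Hence the fourth coordinates of $\Lambda$ form a group $\sigma\Z$ with $\sigma\geq\rho$, and $e_4/\sigma\in\Lambda^*$. Thus $\mu(B)=1$.

The map $\Lambda\mapsto\Lambda\cap\R^3$ is $SL_3(\R)$-equivariant, and it sends $\mu$ to a compactly supported $A$-invariant measure on lattices in $\R^3$ of a fixed covolume. By (F4) this measure has zero entropy, so it is $U_{ij}$-transient for $i,j\leq3$. Pulling back the conull set, the same holds for $\mu$. Next, if $\Lambda$ and $u_{4j}(r)\Lambda$ both lie in $\operatorname{supp}\mu$ and $r\neq0$, then $\Lambda^*$ has two independent vectors in the plane spanned by $e_j,e_4$. As $A$ contracts area in this plane, this contradicts (G1). Hence $\kappa_{4j}=0$, and $h_\mu(b)=\kappa_{14}\leq1$.

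\medskip\noindent\textbf{Case 2: $\mu$ is invariant under no $U_{ij}$.} Draw an arrow $i\to j$ when $\kappa_{ij}>0$. We assume that there is an arrow and derive a contradiction. By (F2), there is no path $i\to j\to k$ with $k\neq i$.

We first find $t\in\mathfrak a$ such that $t_i<t_j$ for exactly one arrow $i\to j$. If there are arrows $i\to j$ and $j\to i$, then every other arrow joins the remaining indices $k,l$, and we take $t_i<t_j$ and $t_k=t_l$. Otherwise no vertex has both an incoming and an outgoing arrow. The identity $h_\mu(a_t)=h_\mu(a_{-t})$ shows that $\sum_j(\kappa_{ij}-\kappa_{ji})$ is the same for $i=1,2,3$. So the arrows are $1\to4$, $2\to4$, $3\to4$, or the three opposite ones, and we take $t=\pm(-2,1,1)$.

Apply (F3) to this $t$ and this $U=U_{ij}$. Suppose that (a) holds. By the product structure, two points of a suitable conull set which lie on one $G_t^-$-orbit lie on one $U$-orbit. Hence, for $\Lambda$ in a set of positive measure, the closed group of translations of $U\cong\R$ that preserve $\mu^U_\Lambda$ up to a scalar is nontrivial. Since $a_t$ contracts this group, Poincar\'e recurrence shows that it equals $\R$. Then $\mu^U_\Lambda$ is proportional to $e^{\lambda r}dr$, and recurrence again gives $\lambda=0$. By ergodicity $\mu$ is $U$-invariant, contrary to our assumption.

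Suppose that (b) holds, and take $V$ small. Choose $0\neq\tau\in\mathfrak a$ with $\tau_i=\tau_j$. If $k,l$ are the other two indices, then $\tau_i,\tau_k,\tau_l$ are distinct. As $a_\tau$ commutes with $U$, we have $\mu^U_{a_\tau\Lambda}=\mu^U_\Lambda$ almost everywhere. By recurrence, there are $\Lambda\in Y$, arbitrarily large $N$ and $g\in V$ such that $\gamma=g^{-1}a_{N\tau}$ stabilizes $\Lambda$.

Since $\gamma$ commutes with $U$, we have $\gamma e_i=\lambda e_i$ and $e_j^\top\gamma=\lambda e_j^\top$, with $\lambda\asymp e^{N\tau_i}$. On $\{v_j=0\}/\R e_i$, the map $\gamma$ is the product of a matrix close to $I$ and $\operatorname{diag}(e^{N\tau_k},e^{N\tau_l})$. Its trace and determinant show that its eigenvalues are $\asymp e^{N\tau_k}$ and $\asymp e^{N\tau_l}$. So $\lambda$ is the only multiple root of the characteristic polynomial of $\gamma$, which is monic and integral with constant term $1$. It follows that $\lambda$ is rational, so $\lambda=1$. Hence $\tau_i=0$, which means that $4\in\{i,j\}$.

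If $j=4$, then $\ker(\gamma-I)^2$ is a $\Lambda$-rational plane containing $e_i$. Its area is contracted along the vector of $\mathfrak a$ with $i$th coordinate $-2$ and other coordinates $1$. If $i=4$, then the image of $(\gamma-I)^2$ is a $\Lambda$-rational plane inside $\{v_j=0\}$. Its area is contracted along the vector with $j$th coordinate $2$ and other coordinates $-1$. Both contradict (G1).
\end{proof}

\section{A covering theorem}

\begin{Theorem}\label{T5}
Let $c,\eps>0$. For all large $T$ there are finite sets $P_0,\dots,P_T\subset(\R/\Z)^3$ and a function $j:E\to\{0,\dots,T\}$ with the following properties, the implied constants depending only on $c$.
\begin{enumerate}[(A)]
\item Each $x\in E$ is within $O(e^{-j(x)}/Q)$ of a point of $P_{j(x)}$.
\item $\#P_j\leq e^jQ^\eps$.
\item At most $Q^\eps$ points of $\bigcup_jP_j$ have two given coordinates in two given intervals of length $1/Q$.
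\item If $j(x)>0$, there is an integer $N\asymp Q$ with $\di{Nx_i}\di{Nx_{i'}}\leq e^{-j(x)}/Q$ for all $i\neq i'$.
\item If Conjecture \ref{C2} holds, then $j(x)\leq\eps T$ for all $x\in E$.
\end{enumerate}
\end{Theorem}

The proof needs a way of counting pieces of orbits, and a description of the places where an orbit is close to $B$.

\medskip\noindent\textbf{Counting.} Let $\KK$ be a compact set of lattices in $\R^d$, $d\in\{3,4\}$, not necessarily unimodular. Fix $r_0\in(0,1/100)$ such that $h\mapsto h\Lambda$ is injective on $\{|h-I|\leq r_0\}$ for all $\Lambda\in\KK$. Let $\Gamma\subset\R^3$. A set $S$ of lattices is \textbf{$\Gamma$-small} if, for all $\Lambda,\Lambda'\in S$ and $w\in\Gamma$, there is $h$ with $|h-I|<r_0$ and $a_w\Lambda'=ha_w\Lambda$. Let $M_\Gamma(S)$ be the least number of $\Gamma$-small sets which cover $S$. For $d=4$ we always take $\KK=K$, and we identify $x\in E$ with $\Lambda_x$.

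\begin{Lemma}\label{L1}
Assume that $a_wS\subset\KK$ for all $w\in\Gamma\cup\Gamma'$.
\begin{enumerate}[(a)]
\item $M_{\Gamma\cup\Gamma'}(S)\leq M_\Gamma(S)M_{\Gamma'}(S)$. If $\Gamma$ is a segment of length $|\Gamma|$, then $M_\Gamma(S)\leq e^{O(1+|\Gamma|)}$.
\item If $\Gamma$ is connected and $\Gamma'$ lies in its convex hull, then $M_{\Gamma'}(S)\leq M_\Gamma(S)$.
\item Let $\Gamma$ be connected, $S$ be $\Gamma$-small and $H\geq1$. Suppose that $z_1,\dots,z_k$, $k\leq3$, belong to every lattice in $S$, and that each $z_i$ satisfies $|a_wz_i|\leq H$ for some $w\in\Gamma$. Then $S$ splits into $O(H^{dk})$ classes such that any two lattices in a class are related by a matrix $h$ which fixes all $z_i$ and satisfies $|a_wha_{-w}-I|<1/10$ on the convex hull of $\Gamma$.
\end{enumerate}
\end{Lemma}

\noindent\textbf{Obstacles.} By (G1), fix $\eta\in(0,\rho)$ such that no lattice in $K$ has two independent vectors with $|v_1|,|v_2|,|v_3|\leq\eta$ and $|v_4|\leq2/\rho$. Let $x\in E$. A primitive vector $v\in\Lambda_x$ with $|v_4|\leq2/\rho$ defines the \textbf{positive obstacle}
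$$\Omega=\{w\in\Delta_0\mid w_i\leq D_i,\ i=1,2,3\},\qquad D_i=\lfloor\log(\eta/|v_i|)\rfloor\in\Z\cup\{\infty\}.$$
A primitive vector $v\in\Lambda_x^*$ with $|v_4|\leq2/\rho$ defines the \textbf{negative obstacle}
$$\Omega=\{w\in\Delta_0\mid w_i\geq D_i,\ i=1,2,3\},\qquad D_i=\lceil\log(|v_i|/\eta)\rceil\in\Z\cup\{-\infty\}.$$
For $w\in\Omega$, the first three coordinates of $a_wv$, respectively $a_{-w}v$, are at most $\eta$ in absolute value. Hence $x$ has finitely many nonempty obstacles, their vectors satisfy $|v_4|\geq\rho$, and distinct obstacles of the same sign are disjoint. A \textbf{wall} of $x$ is a segment contained in $\Omega\cap\{w_i=D_i\}$ for some obstacle $\Omega$ of $x$ and some $i$.

\begin{Lemma}\label{L2}
Let $\delta>0$ and let $\KK$ be a compact set of lattices in $\R^3$. There are $C,R>0$, independent of $T$, such that the following hold for every segment $J\subset\Delta_R$ parallel to a face.
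\begin{enumerate}[(a)]
\item If $S$ is a set of lattices in $\R^3$ with $a_wS\subset\KK$ for all $w\in\Delta_0$ within distance $R$ of $J$, then $M_J(S)\leq Ce^{\delta|J|}$.
\item $M_J(E)\leq Ce^{(1+\delta)|J|}$.
\item If $J$ is a wall of every $x\in S\subset E$, then $M_J(S)\leq Ce^{\delta|J|}$.
\end{enumerate}
\end{Lemma}

\begin{Lemma}\label{L3}
If Conjecture \ref{C2} holds, there is no lattice $L\subset\R^3$ containing $e_3$ for which $\{a_tL\mid t\in\mathfrak a,\ t_3\geq0\}$ is relatively compact.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{T5}]
We may assume $\eps<1/100$. It suffices to prove the theorem with $O(\eps)$ in place of $\eps$, with a constant depending only on $c$. Put $s_0=\lfloor\eps T\rfloor$. For $s\in[s_0,2s_0]$, say that a set \textbf{spans} $\Delta_s$ if it meets all three faces.

\begin{Claim}\label{Cl}
There is a constant $C_1$ such that, if $T$ is large and $\Gamma\subset\Delta_s$ is connected and spans $\Delta_s$, then every $\Gamma$-small subset of $E$ is covered by $Q^{C_1\eps}$ balls of radius $1/Q$.
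\end{Claim}

Indeed, $e_1,e_2,e_3$ belong to every $\Lambda_x$, and $|a_we_i|=e^s$ on $F_i$. Lemma \ref{L1}(c) gives $O(e^{12s})$ classes. Within a class $\Lambda_{x'}=h\Lambda_x$, where $h$ fixes $\R^3$ pointwise and has determinant $1$. So $he_4=e_4+y$ with $y\in\R^3$ and $|y|<1$. Then $h\Lambda_x=\Lambda_{x+y/Q}$, so $x'\equiv x+y/Q$ modulo $\Z^3$. This proves the claim.

We divide $E$ into three parts, assigning each point to the first case that applies.

\medskip\noindent\textbf{Case 1: a positive obstacle $\Omega$ of $x$ spans some $\Delta_s$, $s\in[s_0,2s_0]$.} Replace each $D_i$ by $\min(D_i,T)$, which does not change $\Omega$. Spanning means that
\begin{equation}\label{span}
D_i\geq s,\qquad D_i+D_{i'}\geq T-s\qquad(i\neq i').
\end{equation}
Since $T$ and the $D_i$ are integers, we may take $s$ to be an integer. There are $O(T^4)$ choices of $(s,D_1,D_2,D_3)$, and we fix one. Write the vector of $\Omega$ as $v=(Nx-p,N/Q)$, with $\rho Q\leq N\leq2Q/\rho$. Define
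$$j=j(x)=\max\big(0,\ \min_{i\neq i'}(D_i+D_{i'})-T\big),$$
and put $p/N$ into $P_j$. We have $|Nx_i-p_i|\leq e^{-D_i}$ and $j\leq D_i$ for every $i$. This gives (A) and (D).

To prove (C) for these points, consider $L=\Z^3+\Z p/N$. It is the projection of $\Lambda_x$ along $v$, so by (G2) the lattices $a_wL$, $w\in\Omega$, lie in a compact set $\KK$ depending only on $c$. Take $R$ from Lemma \ref{L2} with $\delta=\eps$, and let
$$\Gamma=\{w\in\Delta_0\mid R\leq w_i\leq D_i-R,\ i=1,2,3\}.$$
By \eqref{span}, $D_1+D_2+D_3\geq\frac32(T-s)\geq T+3R$. So $\Gamma$ contains a point with
$$w_3=\max(R,\ T-D_1-D_2+2R)\leq s+2R,$$
and likewise for the other two coordinates. Apply Lemma \ref{L2}(a) to the at most six sides of $\Gamma$, then Lemma \ref{L1}(b), and then Lemma \ref{L1}(c) with the vectors $e_1,e_2,e_3$. A matrix fixing these vectors is the identity, so there are only $Q^{O(\eps)}$ possible lattices $L$.

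For each of them $L\cap\R e_i=\frac1g\Z e_i$ with $g=O(e^s)$, because $\Omega$ meets $F_i$. Since $L\subset\frac1N\Z^3$, at most $O(e^s)$ points of $L/\Z^3$ have two given coordinates in given intervals of length $1/Q$. This gives (C).

To prove (B), suppose that the minimum defining $j$ is attained by $D_1+D_2$. Put $d_i=\min(D_i,T-2s)$. By \eqref{span}, for $i=1,2$ the set $\Delta_s\cap\{w_i=d_i\}$ is a wall or a vertex of $\Delta_s$. The first of these sets joins $F_3$ to $F_2$, and the second joins $F_3$ to $F_1$. The part of $F_3$ between them has length $d_1+d_2+s-T\leq j+s$. The union of these three segments is connected and spans $\Delta_s$. By Lemma \ref{L2}(b),(c) and Claim \ref{Cl}, the points $x$ under consideration are covered by $e^jQ^{O(\eps)}$ balls of radius $1/Q$. Together with (A) and (C), this gives (B).

Finally, suppose that $j(x)>\eps T$ occurs for arbitrarily large $T$. Put $w=(D_1-j/2,\,D_2-j/2,\,0)$. Then $w+t\in\Omega$ for all $t\in\mathfrak a$ with $t_3\geq0$ and $|t|\leq\eps T/2$, and $e_3\in a_wL$. Under Conjecture \ref{C2}, a limit point of the lattices $a_wL$ contradicts Lemma \ref{L3}. This gives (E).

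\medskip
We will cover each of the other two parts by $Q^{O(\eps)}$ balls of radius $O(1/Q)$. Adding the centers to $P_0$ and setting $j(x)=0$ on these parts will finish the proof.

\medskip\noindent\textbf{Case 2: a negative obstacle $\Omega$ of $x$ spans some $\Delta_s$, $s\in[s_0,2s_0]$.} Now all $D_i\leq2s_0$, so $\Omega\supset\Delta_{2s_0}$. Represent $x$ in $[0,1)^3$, and write the vector of $\Omega$ as $(k,-Q\theta)$, where $\theta=k\cdot x-l$. Then $|\theta|\asymp1/Q$ and $0<|k|\leq Q^{2\eps}$. There are $Q^{O(\eps)}$ choices of $(k,l)$. We fix one, and assume by symmetry that $k_1\neq0$. Let
$$L_x=\{qx-p\mid(p,q)\in\Z^3\times\Z,\ k\cdot p=lq\},$$
a lattice of covolume $|\theta|$. Each $z=qx-p\in L_x$ satisfies $k\cdot z=q\theta$. For $w\in\Omega$ this gives $|q/Q|\ll|a_wz|$. Since $(a_wz,q/Q)\in a_w\Lambda_x$, we get $|a_wz|\gg1$ for $z\neq0$. Thus $a_wL_x$ lies in a fixed compact set for $w\in\Delta_{2s_0}$.

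The vectors $(k_2,-k_1,0)$ and $(k_3,0,-k_1)$ span $k^\perp$ and belong to every $L_x$. For each of them there is a vertex $w$ of $\Delta_{3s_0}$ at which its image under $a_w$ has norm at most $Q^{5\eps}$. Apply Lemma \ref{L2}(a) to the faces of $\Delta_{3s_0}$, and then Lemma \ref{L1}(c). We obtain $Q^{O(\eps)}$ classes in which $L_{x'}=hL_x$ with $h$ fixing $k^\perp$ pointwise. At the center of the triangle $a_w$ is scalar on $\R^3$, so $|h-I|<1$. Hence $hz=z+(k\cdot z)y$ with $|y|<1$.

Write $h(k_1x-le_1)=q'x'-p'$. The map $h$ induces an isomorphism from $L_x/(L_x\cap k^\perp)$ to $L_{x'}/(L_{x'}\cap k^\perp)$, and the coordinate $q$ identifies both groups with the same subgroup of $\Z$. Therefore $q'=\pm k_1$, and
$$\pm k_1x'\equiv k_1x+k_1\theta y\pmod{\Z^3}.$$
So each class is covered by $2|k_1|^3$ balls of radius $O(1/Q)$, as required.

\medskip\noindent\textbf{Case 3: no obstacle of $x$ spans any $\Delta_s$, $s\in[s_0,2s_0]$.} Suppose that, along a sequence $T\to\infty$, this part of $E$ contains $3/Q$-separated sets $S_T$ with $\#S_T>Q^{(C_1+1)\eps}$. For every $\delta>0$ we will cover half of $S_T$ by $e^{O(\delta T)}$ sets to which Claim \ref{Cl} applies. For $\delta$ small compared with $\eps$, this is a contradiction.

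\emph{Step 1: choosing the triangle.} Let $\mu_T$ be the distribution of $a_w\Lambda_x$, with $x\in S_T$ and $w\in\Delta_0$ chosen uniformly. Passing to a subsequence, $\mu_T\to\mu$, an $A$-invariant probability measure on $Y$. By Theorem \ref{T4}, the restriction of $\mu$ to $Y\setminus B$ has zero entropy for $b$.

Let $\ell$ be a large integer, depending on $\mu,\eps,\delta$ but not on $T$. The $\ell$-fold refinement under $b$ of a fixed fine partition of $Y\setminus B$ has entropy $o(\ell)$. By Markov's inequality, at most $e^{\delta\ell}$ of its atoms cover $Y\setminus B$ up to measure less than $\delta\eps$. Enlarging these atoms slightly, we get a union $V$ of at most $e^{\delta\ell}$ open $[0,\ell]\beta$-small sets with $\mu(V\cup B)>1-\delta\eps$.

Let $W$ be the set of $\Lambda$ such that $\Lambda$ or $\Lambda^*$ has a nonzero vector with
$$|v_1|,|v_2|,|v_3|<\eta e^{-\ell-1},\qquad|v_4|<2/\rho.$$
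It is an open neighborhood of $B$, so $\mu_T(V\cup W)>1-\delta\eps$ for large $T$. Call a block $w+[0,\ell]\beta\subset\Delta_0$ \textbf{good} for $x$ if $a_w\Lambda_x\in V$, \textbf{deep} if $a_w\Lambda_x\in W\setminus V$, and \textbf{bad} otherwise. A deep block is contained in an obstacle of $x$.

By Fubini's theorem, there are $s\in[s_0,2s_0]$ and a division of the face $F_3$ of $\Delta_s$ into blocks and two shorter end pieces, for which the average number of bad blocks is at most $\delta T/\ell$. Fix these choices. At least half of the points of $S_T$ have at most $2\delta T/\ell$ bad blocks, and we consider only these points.

\emph{Step 2: a connected spanning set.} Draw $F_3$ horizontally, with its left end on $F_2$ and its right end on $F_1$. Let $\Omega$ be an obstacle of $x$ which meets $F_3$, and call $J=\Omega\cap F_3$ its \textbf{chord}. Suppose that $\Omega$ misses $F_1$. Starting at the right end of $J$, follow the boundary of $\Omega$ inside $\Delta_s$. For positive $\Omega$ we move along the lines $w_2=D_2$, $w_3=D_3$, $w_1=D_1$, in this order. For negative $\Omega$ we move along $w_1=D_1$ and then $w_2=D_2$. If $\Omega$ meets $F_2$, we reach $F_2$ after at most two walls. If not, we reach the left end of $J$ after at most three walls. The symmetric statement holds when $\Omega$ misses $F_2$.

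Let $p_2$ be the rightmost point of $F_3$ lying in an obstacle that meets $F_2$, or the left end of $F_3$ if there is no such point. Let $p_1$ be the leftmost point of $F_3$ lying in an obstacle that meets $F_1$, or the right end if there is none. As no obstacle spans, each $p_i$ is joined to $F_i$ by a path $\gamma_i\subset\Delta_s$ made of at most two walls.

If $p_2$ is strictly to the left of $p_1$, put $J_0=[p_2,p_1]$. Otherwise put $J_0=\varnothing$. In the latter case the endpoints of $\gamma_1$ and $\gamma_2$ alternate on the boundary of $\Delta_s$, so these paths intersect. In both cases
$$\Gamma_x=\gamma_1\cup J_0\cup\gamma_2$$
is connected and spans $\Delta_s$.

\emph{Step 3: detours.} For each deep block in $J_0$ select a chord $J$ containing it. By the choice of $p_1,p_2$, its obstacle misses both $F_1$ and $F_2$. We join the ends of $J$ by a \textbf{detour}, consisting of at most three walls in $\Delta_{s/2}$ of total length at most $7|J|/\eps$, as follows.
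\begin{itemize}
\item For a negative obstacle, use the two walls of Step 2. Each has length $|J|$.
\item For a positive obstacle with $|J|\leq s/2$, use the two walls which meet at the corner $(D_1,D_2,s-|J|)$. Each has length $|J|$.
\item For a positive obstacle with $|J|>s/2$, use the three walls of Step 2. Their total length is at most $3T\leq7|J|/\eps$.
\end{itemize}
Chords of the same sign are disjoint. So the selected chords have total length at most $2T$, there are at most $2T/\ell$ of them, and $O(1/\eps)$ of them are of the third kind.

\emph{Step 4: counting.} Record for $x$ the paths $\gamma_1,\gamma_2$, the segment $J_0$, the types of the blocks, and the selected chords with their signs and detours. Every endpoint of one of these walls or chords has two coordinates in $\Z\cup\{s\}$. Thus there are $O(T^2)$ possible endpoints, of which $O(T)$ lie on $F_3$. Detours of the first two kinds are determined by the chord and its sign. The number of records is therefore at most
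$$T^{O(1/\eps)}\exp\big(O(T\ell^{-1}\log\ell)\big)\leq e^{\delta T}.$$

Let $S$ be the set of points with a given record, and $\Gamma$ their common set $\Gamma_x$. We bound $M_\Gamma(S)$ by a product, using Lemma \ref{L1}(a). The good blocks contribute at most $e^{\delta T}$ in total. The bad blocks and the two leftover pieces of $J_0$ contribute $e^{O(\delta T)}$. Now apply Lemma \ref{L2}(c) with $\delta\eps$ in place of $\delta$, noting that its constant $C$ does not depend on $\ell$. The paths $\gamma_1,\gamma_2$ contribute at most $C^4e^{\delta T}$. A selected chord $J$ lies in the convex hull of its detour, so Lemma \ref{L1}(b) gives $M_J(S)\leq C^3e^{7\delta|J|}$. Hence the deep blocks contribute at most $C^{6T/\ell}e^{14\delta T}$.

For $\ell$ large we conclude that $M_\Gamma(S)\leq e^{O(\delta T)}$. This gives the required cover of half of $S_T$.
\end{proof}

\section{Applications; proofs of Theorems 1--3}

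\begin{Lemma}\label{L4}
Given $m,n$ and $c>0$, for all small $c'>0$ and all $Q\geq1/c'$, the transpose of each matrix in $E_{m,n}(c,Q)$ lies in $E_{n,m}(c'^2,c'Q)$.
\end{Lemma}

\subsection{Proofs of Theorems \ref{T1}, \ref{T2}(a) and \ref{T3}(b)}

By Lemma \ref{L4}, transposition maps $\Exc_{m,n}$ onto $\Exc_{n,m}$, so we may assume $m\geq3$. By \eqref{limsup} we may fix $c$. Let $\eps>0$, and let $\Theta\in E_{m,n}(c,Q)$ with $Q=e^T$ large. Any three entries of a column of $\Theta$ form a point of $E_{3,1}(c,Q)$. Let $j(\Theta)$ be the least value of the function $j$ of Theorem \ref{T5} on these triples.

We count the cubes of a grid of mesh $1/Q$ which contain a matrix with $j(\Theta)=j$. By (A) and (C), once two entries of a column are known to within $1/Q$, there are $O(Q^\eps)$ possibilities for any other entry of that column, to the same precision. If $n\geq3$, the same holds for rows, by Lemma \ref{L4} with $\log c'\in\Z$.

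By (B), there are $e^jQ^{O(\eps)}$ possibilities for a triple attaining the minimum, and hence for its column. If $n\geq2$, there are $Q^{1+O(\eps)}$ possibilities for a second column, again by (B). These two columns leave $Q^{O(\eps)}$ possibilities for the others. So the number of cubes is at most $e^jQ^{\nu+O(\eps)}$, where $\nu=0$ if $n=1$ and $\nu=1$ otherwise.

Inside a given cube, each triple is within $O(e^{-j}/Q)$ of one of $O(Q^\eps)$ points, by (A), (C) and the minimality of $j$. Therefore
\begin{equation}\label{cover}
\{\Theta\mid j(\Theta)=j\}\ \text{ is covered by }\ e^jQ^{\nu+O(\eps)}\ \text{ balls of radius }\ O(e^{-j}/Q).
\end{equation}
The sum of the $\alpha$th powers of all these radii is at most
$$\sum_{j=0}^Te^{(1-\alpha)j}\,Q^{\nu-\alpha+O(\eps)}.$$
For $\nu=0$ and $1/2<\alpha<1$ this is at most $Q^{1-2\alpha+O(\eps)}$. For $\nu=1$ and $\alpha>1$ it is at most $Q^{1-\alpha+O(\eps)}$. When $\eps$ is small these bounds are summable over $T$, which proves the dimension bounds in Theorems \ref{T1} and \ref{T2}(a).

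By \eqref{cover}, the matrices which lie in $E_{m,n}(c,e^T)$ with $j(\Theta)\leq2\eps T$ for infinitely many $T$ form a set of dimension $O(\eps)$. If $n=1$ and some pair of coordinates of $\Theta$ is not very well multiplicatively approximable, then (D) gives $j(\Theta)\leq2\eps T$ whenever $T$ is large and $\Theta\in E_{m,1}(c,e^T)$. Under Conjecture \ref{C2}, (E) gives this inequality for every matrix. Letting $\eps\to0$ completes the proofs of Theorems \ref{T1} and \ref{T3}(b). \qed

\subsection{Proof of Theorem \ref{T3}(a)}

If Conjecture \ref{C1} fails, there are $c\in(0,1)$, arbitrarily large $N$ and vectors $p=(1,a,a')\in\Z^3$ such that $\prod_i\di{qp_i/N}\geq c/N$ whenever $N\nmid q$. Each factor is then at least $1/N$. If $\gcd(u,N)=1$ and $|x-up/N|<1/(2N^2)$, then $\di{qx_i}\geq\frac12\di{qup_i/N}$ for $0<q<N$, so $\chi(x,N-1)\geq c/16$. Thus $\Exc_{3,1}$ contains every point of $(\R/\Z)^3$ lying in infinitely many of these open balls.

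The lattice $L=\Z^3+\Z p/N$ has covolume $1/N$ and no nonzero vector shorter than $(c/N)^{1/3}$. So it has a basis of vectors of norm $O(N^{-1/3})$, which we use to identify it with $\Z^3$. For $d\mid N$, the points $up/N+z$ with $z\in\Z^3$ and $d\mid u$ form a sublattice of index $d$. In our coordinates, it has $H^3/d+O(H^2)$ points in any cube of side $H\geq1$. By M\"obius inversion, such a cube contains
$$H^3\varphi(N)/N+O(H^2N^{o(1)})$$
points with $\gcd(u,N)=1$. This is positive for $H=N^\eps$ and $N$ large, so the centers of our balls are $O(N^{-1/3+\eps})$-dense.

It follows that $\Exc_{3,1}$ contains a dense $G_\delta$ set. Moreover, for $\alpha<1/2$, the balls obtained by raising the radii to the power $\alpha/3$ cover the torus for each large $N$ in our sequence. The mass transference principle \cite{BV} states that if the limsup set of these enlarged balls has full measure, then that of the original balls has dimension at least $\alpha$. So $\dim_H\Exc_{3,1}\geq1/2$, and Theorem \ref{T1} gives equality. \qed

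\subsection{Proof of Theorem \ref{T2}(b)}

Let $Z_N$ be the set of $0<a<N$ for which $a/N$ is a reduced fraction with all partial quotients at most $M$. By Hensley's theorem \cite{He}, for a suitable fixed $M$ we have $\sum_{N\leq X}\#Z_N\gg X^{1.9}$. We restrict to the infinitely many $N$ with $\#Z_N\geq N^{0.8}$. For $a\in Z_N$ the theory of continued fractions gives
\begin{equation}\label{zar}
|k|\,\di{ka/N}\geq\frac1{M+2}\qquad(0<|k|<N).
\end{equation}
For $a,a'\in Z_N$ and $\gcd(u,N)=1$, put
$$\Theta_u=\frac uN\begin{pmatrix}a'&-1\\aa'&-a\end{pmatrix},\qquad Q=\frac N{M+3}.$$
Let $q\neq0$ and $\Pi_+(q)\leq Q$. By \eqref{zar} for $a'$, the integer $k=u(a'q_1-q_2)$ is not divisible by $N$. We have $\Theta_uq=(k/N,ka/N)$, and \eqref{zar} for $a$ gives $\di{k/N}\di{ka/N}\geq1/((M+2)N)$. Both factors are at least $1/N$. Hence $\chi(\Theta,Q)\geq\frac14(M+3)^{-2}$ whenever $|\Theta-\Theta_u|<1/(4N^2)$.

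By Baire's theorem, it remains to choose $a,a'$ so that the $\Theta_u$ become dense modulo $1$ as $N\to\infty$. For a fixed nonzero $l\in\Z^4$, the congruence
$$l_1+l_2a+l_3a'+l_4aa'\equiv0\pmod N$$
has at most $N^{1+o(1)}$ solutions. Indeed, if $(l_3,l_4)\neq0$ their number is at most $\sum_a\gcd(l_3+l_4a,N)$, and otherwise it is $O(N)$. We have at least $N^{1.6}$ pairs available, so we can choose them in such a way that each fixed congruence fails for all large $N$. Applying this to the multiples of $l$, the additive order $d$ of the left-hand side modulo $N$ tends to infinity. The corresponding Fourier coefficient of the uniform measure on the $\Theta_u$ is a normalized Ramanujan sum, of absolute value at most $1/\varphi(d)$. So the $\Theta_u$ equidistribute. \qed

\medskip\noindent\textbf{Remark.} The upper bounds require $\max(m,n)\geq3$ because of Theorem \ref{T4}. For two numbers the acting group has rank one. For $2\times2$ matrices it is the diagonal group of $SL_2(\R)\times SL_2(\R)$, and sums of two planar lattices with bounded orbits supply positive entropy in each factor. We have not determined $\dim_H\Exc_{2,2}$.

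\section{Technical lemmas}

Besides Lemmas \ref{L1}--\ref{L4} we need two more, which serve only to prove Lemma \ref{L2}. Write $u(r)=u_{32}(r)$, so that $bu(r)b^{-1}=u(er)$.

\begin{Lemma}\label{L5}
For every $\delta>0$ there are $\ell\in\mathbb N$ and a neighborhood $Y'$ of $Y$ such that, for every unimodular lattice $\Lambda$, the set $\{r\in[0,1]\mid u(r)\Lambda\in Y'\}$ is covered by at most $e^{\delta\ell}$ open intervals of length $e^{-\ell}$.
\end{Lemma}

\begin{Lemma}\label{L6}
\begin{enumerate}[(a)]
\item Let $Z$ be a compact $b$-invariant set of lattices in $\R^3$ such that $\bigcup_{t\in\mathfrak a,\,t_3\leq0}a_tZ$ is relatively compact. Then $h_{\rm top}(b|_Z)=0$.
\item $h_{\rm top}(b|_Y)\leq1$.
\item Let $v=(0,0,v_3,v_4)$ with $v_3v_4\neq0$, and let $Z_v$ be the compact $b$-invariant set of lattices in $Y$ that contain $v$ as a primitive vector. Then $h_{\rm top}(b|_{Z_v})=0$.
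\end{enumerate}
\end{Lemma}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{L1}]
(a) The intersection of a $\Gamma$-small set and a $\Gamma'$-small set is $(\Gamma\cup\Gamma')$-small. For segments of length at most $1$, compactness of $\KK$ gives $M_\Gamma(S)=O(1)$. A longer segment is cut into such pieces.

(b) Let $\Lambda,\Lambda'$ lie in a $\Gamma$-small set. Choose $h$ with $\Lambda'=h\Lambda$ such that $|a_wha_{-w}-I|<r_0$ at one point of $\Gamma$. The set of $w\in\Gamma$ where this inequality holds is open in $\Gamma$. It is also closed, by smallness and the injectivity in the definition of $r_0$. So it is all of $\Gamma$. The function $w\mapsto|a_wha_{-w}-I|$ is convex, so the inequality extends to the convex hull.

(c) Fix $\Lambda_0\in S$, and write each $\Lambda\in S$ as $h_\Lambda\Lambda_0$, with $h_\Lambda$ as in (b). If $w\in\Gamma$ and $|a_wz_i|\leq H$, then $a_wh_\Lambda^{-1}z_i$ is a vector of norm $O(H)$ in $a_w\Lambda_0\in\KK$. So $h_\Lambda^{-1}z_i$ takes $O(H^d)$ values. Classify $\Lambda$ by these values. For $\Lambda,\Lambda'$ in one class, take $h=h_{\Lambda'}h_\Lambda^{-1}$.
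\end{proof}

\begin{proof}[Proof of Lemma \ref{L5}]
It is enough to prove the statement for $Y$ in place of $Y'$. Indeed, if $\Lambda_k\to\Lambda$ and the neighborhoods $Y_k'$ shrink to $Y$, then an open cover of the set for $(\Lambda,Y)$ eventually covers the set for $(\Lambda_k,Y'_k)$. Only lattices in a fixed compact set are relevant.

Suppose that the statement fails for $Y$. Then for each $N\in\mathbb N$ there are $\Lambda_N$ and an $e^{-N}/2$-separated set $S_N\subset[0,1]$ with $\#S_N>e^{\delta N}$ and $u(S_N)\Lambda_N\subset Y$. Put $\beta'=(-2,1,1)$, so that $a_{\beta'}$ commutes with $u(r)$. Let $\mu$ be a limit point of the distributions of $a_{\sigma\beta+\tau\beta'}u(r)\Lambda_N$, with $r\in S_N$ and $\sigma,\tau\in[0,N]$ uniform. It is an $A$-invariant measure on $Y$, so it is $U_{32}$-transient by Theorem \ref{T4} and (F1).

Put $\delta'=\delta/10$ and let $\ell$ be large. Choose a compact subset of measure greater than $1-\delta'$ of the conull set in the definition of transience. By compactness it has an open neighborhood $V$ such that
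\begin{equation}\label{gap}
\Lambda,\,u(r)\Lambda\in V,\quad|r|\leq1\qquad\Longrightarrow\qquad|r|<e^{-\ell}.
\end{equation}
By averaging, for suitable large $N$ there are $\tau$ and $\sigma\in[0,\ell)$ such that, for half of the $r\in S_N$, we have $a_{(\sigma+i\ell)\beta+\tau\beta'}u(r)\Lambda_N\in V$ for all but $4\delta'N/\ell$ of the indices $0\leq i<\lfloor N/\ell\rfloor$.

Divide these $r$ into at most $2^{N/\ell}$ classes according to the set of exceptional indices. Consider a subset of one class of diameter at most $e^{-\sigma-i\ell}$. If $i$ is not exceptional, then by \eqref{gap} its diameter is at most $e^{-\sigma-(i+1)\ell}$. If $i$ is exceptional, it splits into at most $2e^\ell$ sets of that diameter. Therefore
$$\#S_N\ll_\ell2^{N/\ell}(2e^\ell)^{4\delta'N/\ell}.$$
For large $\ell$ and $N$ this contradicts $\#S_N>e^{\delta N}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L6}]
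(a), (b) Let $\nu$ be an ergodic $b$-invariant measure on $Z$ or on $Y$. It lives on lattices of one covolume. All measures $a_t\nu$ have the same entropy for $b$. Average them over growing squares in the half-plane $t_3\leq0$, and take a limit. The limit is $A$-invariant and compactly supported, and by (F4) its entropy is at least $h_\nu(b)$. So $h_\nu(b)=0$ in (a), by (F4), and $h_\nu(b)\leq1$ in (b), by Theorem \ref{T4}. Now apply the variational principle.

(c) Let $\delta>0$, and take $\ell,Y'$ from Lemma \ref{L5}. For $t\in\mathfrak a$, the map $a_t$ conjugates $b|_{Z_v}$ to $b|_{Z_{a_tv}}$. Taking $t_3$ large, we may therefore assume that $|v_4/v_3|$ is as small as we wish.

Let $\pi$ be the projection to $\R^3$ along $v$. It commutes with $b$. The lattice $a_t\pi(\Lambda)$ is the projection of $a_t\Lambda$ along $a_tv$, so by (G2) the set $\pi(Z_v)$ satisfies the hypothesis of (a). By Bowen's inequality \cite[Theorem 17]{Bo}, topological entropy is at most the entropy of a factor plus the supremum of the entropies of the fibers. It remains to show that each fiber of $\pi$ in $Z_v$ has entropy at most $\delta$.

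For a row vector $\phi$ with $\phi v=0$, put $g(\phi)=I+v\phi/v_3$. These matrices form a group isomorphic to $\R^3$, and each fiber lies in a compact orbit of this group. Conjugation by $b$ multiplies $\phi_1$ by $e^{-1}$ and $\phi_2$ by $e$, and fixes $\phi_3,\phi_4$. Cover the orbit by finitely many cells
$$\{g(\psi)\,g(re_2^\top)\Lambda_0\mid0\leq r\leq1,\ \psi v=0,\ \psi_2=0,\ |\psi|<\eps_1\}.$$
We have $g(re_2^\top)=u_{42}(rv_4/v_3)\,u(r)$. So if $\eps_1$ and $|v_4/v_3|$ are small enough, then for all such $r,\psi$ and every $\Lambda$,
\begin{equation}\label{tilt}
g(\psi)g(re_2^\top)\Lambda\in Y\quad\Longrightarrow\quad u(r)\Lambda\in Y'.
\end{equation}

Let $S\subset[0,1]$ be the set of parameters $r$ of the points of $Z_v$ in one cell, and consider an interval $[r_1,r_1+e^{-i\ell}]$. Apply $b^{i\ell}$, which preserves $Y$ and does not increase $|\psi|$. By \eqref{tilt} and Lemma \ref{L5}, with $\Lambda=b^{i\ell}g(r_1e_2^\top)\Lambda_0$, the part of $S$ in this interval is covered by at most $e^{\delta\ell}$ intervals of length $e^{-(i+1)\ell}$. By induction, $S$ is covered by at most $e^{\delta i\ell}$ intervals of length $e^{-i\ell}$, for every $i$. As $r$ is the only coordinate expanded by $b$, the fiber has entropy at most $\delta$.
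\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
By symmetry we may assume that $J$ is parallel to $\beta$. We attach a compact $b$-invariant set $Z$ to each part of the lemma. In (a) it is $\{L\mid AL\subset\KK\}$, and in (b) it is $Y$. In (c) it is the set of $\Lambda\in Y$ such that $\Lambda$ or $\Lambda^*$ contains a vector $(0,0,v_3,v_4)$ with $\eta/e\leq|v_3|\leq\eta$ and $|v_4|\leq2/\rho$. Here $v_4\neq0$, because $\eta<\rho$.

By Lemma \ref{L6}, $h_{\rm top}(b|_Z)\leq h_0$, where $h_0=1$ in (b) and $h_0=0$ otherwise. To see this in (c), note that $b$ fixes the plane spanned by $e_3,e_4$ pointwise. So every ergodic measure on $Z$ is carried by a single $Z_v$, or by its image under duality, which conjugates $b$ to $b^{-1}$.

Hence, for some $\ell$, the set $Z$ is contained in a union $V$ of at most $e^{(h_0+\delta)\ell}$ open $[0,\ell]\beta$-small sets. If $R$ is large, then $a_w\Lambda\in V$ for every lattice $\Lambda$ under consideration and every $w\in J$ at distance at least $R$ from the ends of $J$. Otherwise, letting $R\to\infty$ would produce a limit point in $Z\setminus V$. In (c) this uses the fact that, at such a point $w$, the vector defining the wall has third coordinate between $\eta/e$ and $\eta$ in absolute value, and first two coordinates at most $\eta e^{-R}$.

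Now cut $J$ into blocks of length $\ell$ and two end pieces of bounded length, and apply Lemma \ref{L1}(a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
Suppose that $L$ exists. Let $\KK$ be the closure of its half-plane orbit, and let $Z=\{L'\mid AL'\subset\KK\}$. By Conjecture \ref{C2}, $Z$ is a union of compact orbits. The isolation theorem \cite[Theorem 2]{CSD} says that each compact orbit has a neighborhood, among lattices of the same covolume, such that every other orbit meeting this neighborhood leaves $\KK$. So $Z$ consists of finitely many orbits.

By compactness, the distance from $a_tL$ to $Z$ tends to zero as $t_3\to\infty$, uniformly in $t_1$. So on some half-plane $t_3\geq R$ we can write uniquely $a_tL=\exp(\xi_t)L_t$, where $L_t\in Z$ and $\xi_t$ is a small matrix with zero diagonal. Uniqueness gives $\xi_{t+t'}=a_{t'}\xi_ta_{-t'}$ for small $t'$, and hence throughout this half-plane. Each $t_i-t_j$ with $i\neq j$, $i,j\leq3$, is unbounded above there, so $\xi_t=0$. Thus $AL$ is compact. This is impossible, since $a_te_3\to0$ as $t_3\to-\infty$.
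\end{proof}

\begin{proof}[Proof of Lemma \ref{L4}]
This is the usual transference argument. Let $\Theta\in E_{m,n}(c,Q)$, and let $w\in\R^m$, $w'\in\R^n$ have nonnegative coordinates with $\sum w_i=\sum w'_j=\log Q$. The unimodular lattice of vectors
$$\big((e^{w_i}(\Theta_iq-p_i))_i,\ (e^{-w'_j}q_j)_j\big),\qquad p\in\Z^m,\ q\in\Z^n,$$
has no nonzero vector shorter than $\min(1,c^{1/m})$. By Mahler's criterion there is $\rho'\in(0,1)$, depending only on $c,m,n$, such that all nonzero vectors
\begin{equation}\label{dual}
\big((e^{-w_i}k_i)_i,\ (e^{w'_j}(l_j-(\Theta^\top k)_j))_j\big),\qquad k\in\Z^m,\ l\in\Z^n,
\end{equation}
of the dual lattice have norm greater than $\rho'$.

Suppose that $k\neq0$, $\Pi_+(k)\leq c'Q$ and $\prod_j\theta_j<c'/Q$, where $\theta_j=\di{(\Theta^\top k)_j}$. By the pigeonhole principle, after multiplying $k$ by a positive integer at most $\lceil1/\rho'\rceil^n$, all $\theta_j$ are at most $\rho'$. If $c'$ is small, we then still have $\Pi_+(k)\leq\rho'^mQ$ and $\prod_j\theta_j\leq\rho'^n/Q$. So we can choose $w,w'$ as above with
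$$e^{w_i}\geq\max(1,|k_i|)/\rho',\qquad e^{w'_j}\theta_j\leq\rho'.$$
This gives a nonzero vector \eqref{dual} of norm at most $\rho'$, a contradiction.
\end{proof}

\begin{thebibliography}{NWY}
\bibitem[BFK]{BFK} P. Bandi, R. Fregoli and D. Kleinbock, \emph{Submanifold-genericity of $\R^d$-actions and uniform multiplicative Diophantine approximation}, arXiv:2504.02258.
\bibitem[BV]{BV} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006), 971--992.
\bibitem[Bo]{Bo} R. Bowen, \emph{Entropy for group endomorphisms and homogeneous spaces}, Trans. Amer. Math. Soc. 153 (1971), 401--414.
\bibitem[CSD]{CSD} J. W. S. Cassels and H. P. F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A 248 (1955), 73--96.
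\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Rigidity of measures: the high entropy case and non-commuting foliations}, Israel J. Math. 148 (2005), 169--238.
\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.
\bibitem[EL1]{EL1} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method}, J. Mod. Dyn. 2 (2008), 83--128.
\bibitem[EL2]{EL2} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10 (2010), 155--241.
\bibitem[EL3]{EL3} M. Einsiedler and E. Lindenstrauss, \emph{Joinings of higher rank torus actions on homogeneous spaces}, Publ. Math. IH\'ES 129 (2019), 83--127.
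\bibitem[He]{He} D. Hensley, \emph{The distribution of badly approximable numbers and continuants with bounded digits}, in Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989, 371--385.
\bibitem[Il]{Il} A. A. Illarionov, \emph{On the cardinality of the exception set in Littlewood's discrete conjecture}, arXiv:2609.08724.
\bibitem[Mi]{Mi} S. Mirzadeh, \emph{Dimension drop for superlevel sets of the uniform Littlewood constant}, arXiv:2611.17189.
\bibitem[Mo]{Mo} N. Moshchevitin, \emph{A note on uniform version of Littlewood inequality and Fibonacci numbers}, arXiv:2605.26188.
\bibitem[NWY]{NWY} V. Neckrasov, C. Wu and B. Yang, \emph{Winning property of counterexamples to the uniform Littlewood's conjecture}, arXiv:2608.24401.
\bibitem[Sch]{Sch} J. Schleischitz, \emph{Disproof of the uniform Littlewood conjecture}, arXiv:2603.12611.
\bibitem[Shu]{Shu} N. Shulga, \emph{The uniform Littlewood conjecture fails on a set of positive Hausdorff dimension}, arXiv:2608.25059.
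\end{thebibliography}

\end{document}
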